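\documentclass{amsart}
\usepackage{amssymb,esint}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Square Functions and Rectifiability of Quasispheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quasiconformal map of $\RR^n$ with pointwise dilatation $K_f(x)$. We prove that $f(S^{n-1})$ is a bi-Lipschitz sphere whenever $\int_{B(z,1)}(K_f(x)-1)^2|x-z|^{-n}dx$ is bounded for $z\in S^{n-1}$. This removes the logarithm from the Dini condition of Badger, Gill, Rohde and Toro, and replaces the maximal dilatation by an average. Finiteness of the integral at every point gives rectifiability, and a small Carleson norm gives a chord-arc surface with small constant. The results hold in every codimension. We show that the square Dini condition is sharp, and that for $n\geq3$ a small Carleson norm does not yield bi-Lipschitz parameterizations. The latter example gives a negative answer to Semmes's question on bi-Lipschitz parameterizations of chord-arc surfaces with small constant.
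\end{abstract}

\maketitle

\section{Introduction}

The image of the unit sphere $S^{n-1}$ under a quasiconformal map $f:\RR^n\to\RR^n$, $n\geq 2$, is called a \emph{quasisphere}. Quasispheres can be fractal, as the snowflake curve and the snowballs of David and Toro \cite{DT1} show. Their size is governed by the failure of $f$ to be conformal near the sphere. Mattila and Vuorinen \cite{MV} proved that the dimension tends to $n-1$ as the dilatation $K$ tends to $1$, and Prause \cite{P} bounded the excess dimension by $C(K-1)^2\log^2(1/(K-1))$. This paper is about two finer questions: when is a quasisphere rectifiable, and when is it a bi-Lipschitz sphere?

A homeomorphism $f\in W^{1,n}_{\mathrm{loc}}$ of $\RR^n$ is \emph{$K$-quasiconformal} if
\[
K_f(x)=\max\left\{\frac{\|Df(x)\|^n}{|Jf(x)|},\ \frac{|Jf(x)|}{\min_{|v|=1}|Df(x)v|^n}\right\}\leq K\quad\text{almost everywhere}.
\]
Put $\tK_f(x)=K_f(x)-1$, and let $\tK_f(A_t)$ be its essential supremum on the annulus $A_t=\{1-t<|x|<1+t\}$.

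In the plane, square Dini conditions on $\tK_f(A_t)$ go back to Carleson \cite{C} and to Anderson, Becker and Lesley \cite{ABL}. In all dimensions, the Dini condition with exponent $1$ makes $f|_{S^{n-1}}$ Lipschitz \cite{MV}. Badger, Gill, Rohde and Toro \cite{BGRT} proved that
\[
\int_0^1\left(\tK_f(A_t)\log\frac1{\tK_f(A_t)}\right)^2\frac{dt}t<\infty
\]
gives local $(1+\delta)$-bi-Lipschitz parameterizations of $f(S^{n-1})$ for all $\delta>0$, and they asked whether the logarithm is needed. Their proof passes through a square Dini condition on $\tH_f(B(z,t))$, the weak quasisymmetry constant of $f$ on $B(z,t)$ minus one. Azzam, Badger and Toro \cite{ABT} then treated planes of any codimension. They obtained bi-Lipschitz parameterizations when $\int_0^1\tH_f(B(z,t))^2dt/t$ is locally bounded in $z$, and big pieces of bi-Lipschitz images under the corresponding Carleson condition. Our first result identifies the correct Dini condition.

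\begin{theorem}\label{Dini}
\emph{(i)} If $f$ is quasiconformal and $\int_0^1\tK_f(A_t)^2dt/t<\infty$, then $f(S^{n-1})$ has local $(1+\delta)$-bi-Lipschitz parameterizations for every $\delta>0$. In particular, it is rectifiable and has finite $\Haus^{n-1}$ measure.

\emph{(ii)} There is $a=a(n)>0$ with the following property. If $M$ is nondecreasing, $M(t)\geq t^a$ for small $t$, and $\int_0^1M(t)^2dt/t=\infty$, then there is a quasiconformal $f$ with $\tK_f(A_t)\leq M(t)$ for $0<t<1$ such that $\Haus^{n-1}$ is not $\sigma$-finite on $f(S^{n-1})$.
\end{theorem}

Part (ii) extends the examples for the exponents $2+\epsilon$ that \cite{BGRT} draws from \cite{DT1}. For $n\geq3$ it is false without some lower bound on $M$; see Remark \ref{rigid}. Part (i) alone could also be approached through Reshetnyak's stability theorem, which is linear in $K-1$ for $K$ near $1$ (see \cite[Chapter 4]{Re} and \cite{Z}). The results below need more, since they allow large dilatation arbitrarily close to the sphere.

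From now on $1\leq d\leq n-1$, and $\Sigma\subset\RR^n$ is either a $d$-plane or a smooth compact connected $d$-manifold without boundary. We write $\sigma=\Haus^d|_\Sigma$ and define the square function
\begin{equation}\label{Qdef}
Q_f(z,r)=\int_{B(z,r)}\frac{\tK_f(x)^2}{|x-z|^n}\,dx .
\end{equation}
Since $\tK_f\leq C\tH_f(B)$ almost everywhere in a ball $B$, we have $Q_f(z,r)\leq C\int_0^r\tH_f(B(z,t))^2dt/t$. Thus a condition on $Q_f$ is weaker than its counterpart in \cite{BGRT} or \cite{ABT}. Here is the main theorem.

\begin{theorem}\label{Bilip}
Let $f$ be quasiconformal, and suppose that $\sup_{z\in\Sigma}Q_f(z,1)<\infty$. Then there is a homeomorphism $\Phi$ of $\Sigma$ such that $f\circ\Phi$ is locally bi-Lipschitz, and hence bi-Lipschitz if $\Sigma$ is compact. If $\sup_{z\in\Sigma}Q_f(z,r)\to0$ as $r\to0$, then $f(\Sigma)$ has local $(1+\delta)$-bi-Lipschitz parameterizations for every $\delta>0$.
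\end{theorem}

The first assertion involves no smallness. For rectifiability, no uniformity is needed either.

\begin{theorem}\label{Rect}
Let $f$ be $K$-quasiconformal and let $E=\{z\in\Sigma:Q_f(z,1)<\infty\}$.
\begin{enumerate}
\item[(i)] The set $f(E)$ is $d$-rectifiable, and $A\subset E$ is $\Haus^d$-null if and only if $f(A)$ is. At $\sigma$-almost every point of $E$, the map $f|_\Sigma$ has a nonzero conformal differential. If $d=n-1$, so does $f$ itself.
\item[(ii)] There is $\Lambda=\Lambda(n,K)$ such that, if $\exp(\Lambda Q_f(\cdot,1))\in L^1_{\mathrm{loc}}(\sigma)$, then $f(\Sigma)$ is $d$-rectifiable and has locally finite $\Haus^d$ measure.
\item[(iii)] In all cases, $\dim_Hf(\Sigma)\leq d+C(n)(K-1)^2$.
\end{enumerate}
\end{theorem}

When $\Sigma$ is a $d$-plane, we consider the measure and the Carleson norm
\[
d\mu_f=\tK_f(x)^2\dist(x,\Sigma)^{d-n}dx,\qquad \|\mu_f\|=\sup_{z\in\Sigma,\,r>0}r^{-d}\mu_f(B(z,r)).
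\]
In the plane this norm is familiar from the work of Semmes \cite{S1}, Astala and Zinsmeister \cite{AZ}, and Bishop and Jones \cite{BJ}. Let $v_d$ be the volume of the unit $d$-ball. A set is \emph{$\delta$-Reifenberg flat} if, in each ball $B(w,R)$ centered on it, it is within Hausdorff distance $\delta R$ of a $d$-plane.

\begin{theorem}\label{Carl}
Let $f$ be $K$-quasiconformal and let $\Sigma$ be a $d$-plane.
\begin{enumerate}
\item[(i)] If $\|\mu_f\|<\infty$, then each ball $B(w,R)$ centered on $f(\Sigma)$ contains a subset of $f(\Sigma)$ of measure at least $cR^d$ that is $C$-bi-Lipschitz equivalent to a subset of $\RR^d$. The constants depend on $n$, $K$ and $\|\mu_f\|$, and $C\to1$ as $\|\mu_f\|\to0$.
\item[(ii)] If $\|\mu_f\|\leq\epsilon(n,K,\delta)$, then $f(\Sigma)$ is $\delta$-Reifenberg flat and uniformly rectifiable, and $\Haus^d(f(\Sigma)\cap B(w,R))\leq(1+\delta)v_dR^d$ for all $w\in f(\Sigma)$ and $R>0$.
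\end{enumerate}
\end{theorem}

Part (i) includes the case $d=1$, which was left open in \cite[Theorem 1.4]{ABT} under the stronger hypothesis on $\tH_f$. In codimension one, the conclusion of (ii) describes a \emph{chord-arc surface with small constant}, that is, a surface whose unit normal has small BMO norm \cite{S2,KT}.

It is natural to hope that a small Carleson norm can replace boundedness in Theorem \ref{Bilip}, as it does for curves. This fails in every higher dimension.

\begin{theorem}\label{Counter}
Let $n\geq3$, $\Sigma=\RR^{n-1}$ and $\delta>0$.
\begin{enumerate}
\item[(i)] There is a $2$-quasiconformal $f$ with $\|\mu_f\|\leq\delta$ such that no neighborhood of $f(0)$ in $f(\Sigma)$ has a bi-Lipschitz embedding into $\RR^{n-1}$.
\item[(ii)] For every $L_*<\infty$ there is a smooth, $\delta$-Reifenberg flat hypersurface in $\RR^n$, diffeomorphic to $\Sigma$ and equal to $\Sigma$ outside a compact set, whose unit normal has BMO norm at most $\delta$ and which is not $L_*$-bi-Lipschitz equivalent to $\RR^{n-1}$.
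\end{enumerate}
\end{theorem}

Part (ii) answers in the negative Semmes's question whether chord-arc surfaces with small constant have bi-Lipschitz parameterizations with uniform bounds. This is Question 7 of \cite{HS}, reported as open in the survey \cite{DPT}. The obstruction that we use is due to Bishop \cite{B}. He found a carpet of zero area whose images must contain rectifiable curves, and used it to build an Ahlfors regular, linearly locally connected surface in $\RR^3$ that is not a bi-Lipschitz plane. What we add is that this obstruction can be realized with arbitrarily small chord-arc constant.

In \S2 we bound the distance from $f$ to the similarities by $L^2$ averages of $\tK_f$. In \S3 we prove Theorems \ref{Bilip} and \ref{Dini}(i) by a flow, which is a continuous analogue of the Reifenberg constructions in \cite{T,DT2}. In \S4 we prove Theorems \ref{Rect} and \ref{Carl} by a packing estimate, modeled on exponential martingale inequalities such as that of \cite{CWW}. The examples are in \S5.

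\section{Local Bounds on Approximation by Similarities}

The aim of this section is a linear estimate for the distance from $f$ to the similarities that is valid for every $K$. Related rigidity estimates are due to Reshetnyak \cite{Re} and to Faraco and Zhong \cite{FZ}.

In \S\S2--4, $f$ is $K$-quasiconformal and, without loss of generality, sense-preserving. We write $k=\tK_f$. Constants, including those implicit in $\approx$, depend only on $n$ and $K$ unless we say otherwise. Matrices carry the Hilbert--Schmidt norm, and $B_r=B(0,r)$. A \emph{similarity} of ratio $\lambda\geq0$ is a map $x\mapsto b+\lambda Rx$ with $R\in SO(n)$.

We use four standard facts; see \cite{H,IM}. First, $f$ is quasisymmetric, so that $L(z,t)=t^{-1}\diam f(B(z,t))$ satisfies
\begin{equation}\label{qs}
|f(x)-f(z)|\approx|x-z|\,L(z,|x-z|),\qquad L(z',t')\approx L(z,t)
\end{equation}
for $|z-z'|\leq10t$ and $1/10\leq t'/t\leq10$. Second, the $K$-quasiconformal maps with $f(0)=0$ and $L(0,1)=1$ form a compact family. Third, by Gehring's theorem this family is bounded in $W^{1,p}(B_1)$ for some $p>n$. Fourth, a sense-preserving $1$-quasiconformal map of a domain is holomorphic if $n=2$ and M\"obius if $n\geq3$.

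Define
\[
\Omega(z,t)=\frac1{tL(z,t)}\min_A\Big(\fint_{B(z,t)}|f-A|^2\Big)^{1/2},\qquad \kappa(z,t)=\Big(\fint_{B(z,t)}k^2\Big)^{1/2},
\]
where $A$ runs over the similarities. Note that $\Omega\leq1$.

\begin{theorem}\label{decay}
There is $\theta=\theta(n,K)\in(0,1/4]$ such that $\Omega(z,\theta t)\leq\frac12\Omega(z,t)+C\kappa(z,t)$ for all $z$ and $t$.
\end{theorem}

The ratio of the extreme singular values of $M=Df(x)$ is at most $1+k(x)$. Therefore
\begin{equation}\label{matrix}
0\leq\Big(\frac{|M|^2}n\Big)^{n/2}-\det M\leq Ck^2|M|^n,\qquad \Big|M^TM-\frac{|M|^2}nI\Big|\leq Ck|M|^2 .
\end{equation}

\begin{lemma}\label{cacc}
If $u=f-\id$ satisfies $|u|\leq1$ on $B_1$, then $\int_{B_{1/2}}|Du|^2\leq C\int_{B_1}(k^2+|u|^2)$.
\end{lemma}

\begin{proof}
Put $X=Du$ and $P(X)=\det(I+X)-1-\tr X$. We claim that
\begin{equation}\label{point}
c(|X|^2+|X|^n)\leq P(X)+Ck^2 .
\end{equation}
If $|X|\geq R$, with $R=R(n,K)$ large, this follows from $\det M\geq\|M\|^n/K$. If $|X|\leq R$, it follows from \eqref{matrix} and the convexity inequality
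\[
\big(|M|^2/n\big)^{n/2}=\big(1+\tfrac2n\tr X+\tfrac1n|X|^2\big)^{n/2}\geq1+\tr X+\tfrac12|X|^2 .
\]
Now $P(X)$ is the sum of the principal minors of $X$ of orders $m=2,\dots,n$. Let $\zeta$ be a cutoff function for $B_{1/2}$ in $B_1$. Integrating each minor by parts and using Young's inequality, we get
\[
\Big|\int\zeta^nP(Du)\Big|\leq C\sum_{m=2}^n\int_{B_1}\zeta^{n-1}|u||Du|^{m-1}\leq\frac c2\int\zeta^n(|Du|^2+|Du|^n)+C\int_{B_1}|u|^2 .
\]
Multiply \eqref{point} by $\zeta^n$, integrate, and absorb.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
We may take $z=0$ and $t=1$, and we omit $z$ from the notation. The number $\theta$ will be fixed at the end. If no constant $C$ works, there are normalized maps $f_j$ with $\Omega_j(\theta)>\frac12\Omega_j(1)+j\kappa_j(1)$. Trivially $\Omega_j(\theta)\leq C_\theta\Omega_j(1)$, so $\Omega_j(1)>0$ and $\kappa_j(1)/\Omega_j(1)\to0$. Pass to a subsequence converging to a quasiconformal map $f$.

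\emph{Case 1: $\Omega_f(1)>0$.} By Gehring's theorem, $\int_{B_1}k_j^2|Df_j|^n\to0$. By \eqref{matrix}, lower semicontinuity and the weak continuity of Jacobians, $f$ is conformal in $B_1$. For such maps $L(\theta)\approx|Df(0)|\approx L(1)$, and
\[
\sup_{B_{1/2}}|D^2f|\leq C\|f-A\|_{L^2(B_1)}\quad\text{for every affine }A.
\]
For $n=2$ these are the estimates of Koebe and Cauchy. For a M\"obius map with no pole in $B_1$, the displayed bound follows from Taylor's formula on a small fixed ball, because $|D^2f|+|D^3f|\leq C|D^2f(0)|$ on $B_{1/2}$. The first-order Taylor polynomial of $f$ at $0$ is a similarity. Hence $\Omega_f(\theta)\leq C_1\theta\,\Omega_f(1)$.

\emph{Case 2: $\Omega_f(1)=0$.} After composing with similarities, we may assume that the minimizer for $\Omega_j(1)$ is the identity and that $u_j=f_j-\id\to0$ uniformly on $B_1$. Put $\epsilon_j^2=\fint_{B_1}|u_j|^2$. By Lemma \ref{cacc}, a subsequence of $w_j=u_j/\epsilon_j$ converges to some $w$, weakly in $W^{1,2}(B_{1/2})$ and strongly in $L^2(B_{1/2})$.

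Let $\mathcal Su$ be the trace-free symmetric part of $Du$. The second inequality in \eqref{matrix} gives $|\mathcal Su_j|\leq C(k_j+|Du_j|^2)$. So
\[
\|\mathcal Sw_j\|_{L^1(B_{1/2})}\leq C(\kappa_j(1)/\epsilon_j+\epsilon_j)\to0,
\]
and $\mathcal Sw=0$. Thus $w$ is holomorphic if $n=2$, and a polynomial of degree at most two if $n\geq3$ (see \cite{Re}). In both cases $|w(x)-w(0)-Dw(0)x|\leq C|x|^2$ on $B_{1/4}$. The map $x\mapsto\epsilon_jw(0)+\exp(\epsilon_jDw(0))x$ is a similarity. Comparing $f_j$ with it gives $\limsup\Omega_j(\theta)/\Omega_j(1)\leq C_2\theta$.

The constants $C_1,C_2$ do not depend on $\theta$. If $\theta\max(C_1,C_2)<1/2$, both cases are contradictory.
\end{proof}

We next replace $\Omega$ by a smooth majorant. If $\Sigma$ is a plane, put $r_\Sigma=\infty$. Otherwise choose $r_\Sigma\leq1$ so that the second fundamental form of $\Sigma$ is bounded by $1/r_\Sigma$ and, in each ball $B(z,10r_\Sigma)$ with $z\in\Sigma$, the manifold is a $\frac1{10}$-Lipschitz graph over $T_z\Sigma$. Define $\alpha\in(0,1/2]$ by $\theta^\alpha=1/2$. For a fixed finite $r\leq r_\Sigma$, set
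\begin{gather*}
\omega(z,t)^2=\int_{\RR^n}\frac{t^\alpha k(x)^2\,dx}{(t^2+|x-z|^2)^{(n+\alpha)/2}}+\Big(\frac t{r_\Sigma}\Big)^\alpha,\\
U(z,t)=\int_t^r\omega(z,s)^2\frac{ds}s,\qquad Q(z,t,r)=\int_{B(z,r)}\frac{k(x)^2\,dx}{(t+|x-z|)^n}.
\end{gather*}

\begin{lemma}\label{omega}
For $0<t\leq r$:
\begin{enumerate}
\item[(a)] $\Omega\leq C\omega$, $\omega\leq C$, and $t|\nabla_{z,t}\,\omega^2|+t|\nabla_zU|\leq C\omega^2$;
\item[(b)] $U(z,t)\leq CQ(z,t,r)+C\omega(z,r)^2$ and $\omega(z,t)^2\leq CQ_f(z,r)+C(t/r)^\alpha$;
\item[(c)] there is a similarity $A$ of ratio $\lambda\approx L(z,t)$ with $|f-A|\leq o(1)\lambda t$ on $B(z,20t)$, where $o(1)\to0$ as $\omega(z,t)\to0$, at a rate depending only on $n$ and $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterating Theorem \ref{decay} gives $\Omega(z,t)\leq C\sum_{j\geq1}2^{-j}\kappa(z,\theta^{-j}t)$. Since $\kappa(z,\theta^{-j}t)\leq C2^{j/2}\omega(z,t)$, we get $\Omega\leq C\omega$. The bounds on $\omega$ and its derivatives are immediate from the kernel. The bound on $\nabla_zU$ follows from them and from $\omega(z,s)^2\leq(s/t)^\alpha\omega(z,t)^2$ for $s\geq t$.

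For (b), note that $\int_t^rs^{\alpha-1}(s+\rho)^{-n-\alpha}ds$ is at most $C(t+\rho)^{-n}$, and is at most $Cr^\alpha\rho^{-n-\alpha}$ when $\rho\geq r$. This gives the first estimate. For the second, split the integral defining $\omega^2$ at $|x-z|=r$. Finally, (c) follows from $\Omega(z,20t)\leq C\omega(z,t)$ by compactness.
\end{proof}

By (a), the values of $\omega$ at nearby points and comparable scales are comparable.

\section{Flows and Bi-Lipschitz Parameterizations}

In this section we prove Theorem \ref{Bilip}. We mollify $f$ and move the resulting surfaces in their normal direction. The induced metric then changes only to second order in $\omega$. Where $\omega$ is large, we switch to a conformal metric of the right size. Let $g$ be the induced metric on $\Sigma$, $\nabla$ its connection, and $e$ the Euclidean metric.

\begin{lemma}\label{metric}
For each $0<\epsilon\leq\epsilon_0(n,K)$ there are metrics $g_t$ and vector fields $Y_t$ on $\Sigma$, smooth in $(z,t)\in\Sigma\times(0,r]$, such that, with $L=L(z,t)$,
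\begin{gather}
g_t\approx L^2g,\qquad |Y_t|\leq C\min(\omega,\epsilon),\qquad t|\nabla g_t|\leq C_\epsilon\,\omega L^2,\label{m1}\\
t\,|\partial_tg_t-\mathcal L_{Y_t}g_t|\leq C_\epsilon\,\omega^2L^2.\label{m2}
\end{gather}
Here $\mathcal L$ is the Lie derivative, and only $C_\epsilon$ depends on $\epsilon$. For fixed $\epsilon$, we have $g_t=(1+o(1))\lambda^2g$ on $\Sigma\cap B(z,10t)$ in the notation of Lemma \ref{omega}(c).
\end{lemma}

\begin{proof}
Let $\phi\geq0$ be a radial mollifier supported in $B_1$ and positive on $B_{1/2}$. Put $f_t=f*\phi_t$ and $F_t=f_t|_\Sigma$. Convolution with $\phi_t$ fixes affine maps. So if $A$ is the minimizer for $\Omega(z,t)$, then at $z$
\begin{equation}\label{moll}
|Df_t-DA|+|\partial_tF_t|+t|\nabla\partial_tF_t|+t|\nabla^2F_t|\leq C\omega L .
\end{equation}
The curvature of $\Sigma$ is accounted for by $t/r_\Sigma\leq\omega$. By compactness, $\min_b\fint_{B(z,t)}|f-b|^2\approx(tL)^2$. Hence, if $\omega\leq\epsilon_0$, the ratio of $A$ is comparable to $L$, and $F_t^*e\approx L^2g$. At such points write
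\[
\partial_tF_t=\nabla F_t(Y^0)+Z,\qquad Z\perp\text{range of }\nabla F_t .
\]
Then $|Y^0|+t|\nabla Y^0|\leq C\omega$ and $|Z|\leq C\omega L$.

The smooth function $\hat L=(Jf*\phi_t)^{1/n}$ satisfies $\hat L\approx L$ and $t|\nabla_{z,t}\hat L|\leq CL$. Let $\chi=\chi_0(\omega^2/\epsilon^2)$, where $\chi_0$ is a cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$. Then $t|\nabla_{z,t}\chi|\leq C$. Define
\[
g_t=\chi F_t^*e+(1-\chi)\hat L^2g,\qquad Y_t=\chi Y^0 .
\]
The first two bounds in \eqref{m1} are clear. Where $\omega\geq\epsilon/2$, each of $\nabla g_t$, $\partial_tg_t$ and $\mathcal L_{Y_t}g_t$ is $O(L^2/t)$, and this gives the other two. Where $\omega<\epsilon/2$, we have $g_t=F_t^*e$. Differentiating $\langle Z,\nabla F_t\rangle=0$ then gives
\[
\partial_tg_t-\mathcal L_{Y_t}g_t=-2\langle Z,\nabla^2F_t\rangle,
\]
and \eqref{moll} applies. The last assertion holds because $Df_t=DA+o(\lambda)$ on $B(z,10t)$ for the similarity $A$ of Lemma \ref{omega}(c).
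\end{proof}

For the rest of this section, fix $\epsilon=\epsilon(n,K)$ so that $|Y_t|\leq1/10$. Let $d_r$ be the distance function of $g_r$.

\begin{proposition}\label{twopoint}
There is a continuous proper surjection $\Phi:\Sigma\to\Sigma$ with the following properties. If $U(x,0)<\infty$, then $\Phi^{-1}(x)$ is one point. If $x=\Phi(a)$, $y=\Phi(b)$ and $0<t=|x-y|\leq r$, then
\begin{equation}\label{two}
\left|\log\frac{d_r(a,b)}{|f(x)-f(y)|}\right|\leq CU(x,t)+C .
\end{equation}
If $\omega\leq\eta$ on $\Sigma\times(0,r]$, then $|\Phi(a)-a|\leq C\eta r$, and the last term in \eqref{two} may be replaced by a quantity that tends to $0$ with $\eta$.
\end{proposition}

\begin{proof}
Let $\varphi_t$ be the diffeomorphisms of $\Sigma$ defined by $\partial_t\varphi_t=-Y_t\circ\varphi_t$ and $\varphi_r=\id$. Since $|Y_t|\leq1/10$, they converge uniformly as $t\to0$ to a proper surjection $\Phi$, and $|\varphi_t-\Phi|\leq t/10$. We have
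\[
\partial_t(\varphi_t^*g_t)=\varphi_t^*(\partial_tg_t-\mathcal L_{Y_t}g_t).
\]
Suppose that $\varphi_t(a')\in B(x,3t)$. Then $\omega(\varphi_s(a'),s)\leq C\omega(x,s)$ for $t\leq s\leq r$. By \eqref{m2}, the map $\varphi_t:(\Sigma,g_r)\to(\Sigma,g_t)$ distorts lengths at $a'$ by a factor at most $e^{CU(x,t)}$.

Put $x'=\varphi_t(a)$ and $y'=\varphi_t(b)$, so that $\frac45t\leq|x'-y'|\leq\frac65t$. These points are joined in $\Sigma\cap B(x,3t)$ by a curve of length at most $2t$. Conversely, every curve from $x'$ to $y'$ has an initial arc in $B(x,3t)$ of length at least $|x'-y'|$. On this ball $g_t\approx L(x,t)^2g$. Pulling curves back by $\varphi_t$, we find that $d_r(a,b)$ equals $tL(x,t)$ up to a factor $Ce^{CU(x,t)}$. By \eqref{qs}, this is \eqref{two}.

If $\Phi(a)=\Phi(b)=x$, the same argument gives $d_r(a,b)\leq Ce^{CU(x,t)}tL(x,t)$ for every $t\leq r$. This tends to $0$ with $t$ when $U(x,0)<\infty$.

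Finally, suppose that $\omega\leq\eta$. Then $|\varphi_t-\Phi|\leq C\eta t$ and $t/r_\Sigma\leq\eta$. So $|x'-y'|$ and the length of the joining curve are $(1+o(1))t$. Also $g_t=(1+o(1))\lambda^2g$ on the ball, and $|f(x)-f(y)|=(1+o(1))\lambda t$. This gives the refinement.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{Bilip} and \ref{Dini}(i)]
If $Q_f(\cdot,1)$ is bounded on $\Sigma$, then so is $U(\cdot,0)$, by Lemma \ref{omega}(b). Hence $\Phi$ is a homeomorphism, and \eqref{two} shows that $f\circ\Phi$ is locally bi-Lipschitz.

If $Q_f(z,r)\to0$ uniformly, then by Lemma \ref{omega}(b) we can choose $r$ so that $\omega$ and $U$ are as small as we like on $\Sigma\times(0,r]$. Then $f\circ\Phi$ is locally $(1+\delta)$-bi-Lipschitz on $(\Sigma,g_r)$. This is a smooth Riemannian manifold, so it has charts with bi-Lipschitz constant arbitrarily close to $1$. Theorem \ref{Bilip} follows.

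Theorem \ref{Dini}(i) is a special case, because $Q_f(z,r)\leq C\int_0^r\tK_f(A_t)^2dt/t$ for $z\in S^{n-1}$.
\end{proof}

\section{Packing Estimates and Rectifiability}

Theorems \ref{Rect} and \ref{Carl} rest on the next estimate. We first apply it and then prove it. Fix $z_0\in\Sigma$ and a finite $r\leq r_\Sigma$, and put $L_0=L(z_0,r)$.

\begin{theorem}\label{packing}
For each $p\in\RR$ there are $\Lambda$ and $C$, depending only on $n$, $K$ and $p$, such that
\[
\sum_ir_i^d\,L(z_i,r_i)^p\,e^{-\Lambda Q(z_i,r_i,r)}\leq Cr^dL_0^p
\]
for every disjoint family of balls $B(z_i,r_i)$ with $z_i\in\Sigma\cap B(z_0,r)$ and $r_i\leq r$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Rect}]
It suffices to work in $\Sigma_0=\Sigma\cap B(z_0,r/2)$. Put $E_m=\{z\in\Sigma_0:Q_f(z,r)\leq m\}$. Theorem \ref{packing} with $p=\pm1$ and the $5r$-covering lemma give
\begin{equation}\label{weak}
\sigma\big\{z\in E_m:L(z,t)/L_0\notin[\tau^{-1},\tau]\text{ for some }t\leq r\big\}\leq Ce^{\Lambda m}r^d/\tau .
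\end{equation}
By \eqref{qs}, $f$ is bi-Lipschitz on the rest of $E_m$. So, apart from a $\sigma$-null set, $E$ is a countable union of sets on which $f$ is bi-Lipschitz.

Now let $A\subset\Sigma_0$, and let $O\supset A$ be relatively open in $\Sigma_0$. Choose arbitrarily small disjoint balls $B_i=B(z_i,r_i)$, with $z_i\in A$ and $B_i\cap\Sigma\subset O$, such that the balls $5B_i$ cover $A$. By Cauchy--Schwarz and Theorem \ref{packing} with $p=2d$,
\[
\sum_i(\diam f(5B_i))^d\leq Cr^{d/2}L_0^d\Big(\sum_ir_i^de^{\Lambda Q(z_i,r_i,r)}\Big)^{1/2}.
\]
If $A\subset E_m$, the last sum is at most $Ce^{\Lambda m}\sigma(O)$. Hence $f$ maps null subsets of $E$ to null sets, and the first sentence of (i) follows.

In general, $Q(z_i,r_i,r)\leq Q_f(z,r)+C$ for all $z\in B_i$. So if $e^{\Lambda Q_f(\cdot,r)}$ is integrable on $\Sigma_0$, then for all Borel sets $A\subset\Sigma_0$,
\begin{equation}\label{area}
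\Haus^d(f(A))\leq Cr^{d/2}L_0^d\Big(\int_Ae^{\Lambda Q_f(z,r)}d\sigma\Big)^{1/2}.
\end{equation}
Taking $A=\Sigma_0$ and $A=\Sigma_0\setminus E$ proves (ii).

By \eqref{weak} and Stepanov's theorem, at almost every $z\in E$ the map $f|_\Sigma$ is differentiable and $L(z,t)$ stays bounded away from $0$ and $\infty$. Moreover $\omega(z,t)\to0$ by Lemma \ref{omega}(b). So every subsequential limit of $(f(z+tx)-f(z))/t$ is a nonconstant similarity that extends the differential of $f|_\Sigma$. If $d=n-1$, there is only one such similarity. This completes (i).

For (iii) we may assume that $K\leq2$, so that all constants depend only on $n$. Note that $Q(z,s,r)\leq C(K-1)^2\log(2r/s)$. Take a maximal disjoint family of balls $B_i$ of radius $s$ centered in $\Sigma_0$. Theorem \ref{packing} with $p=n$ and H\"older's inequality give
\[
\sum_i(\diam f(2B_i))^q\leq C(r,L_0)\,s^{q-d-C(K-1)^2}\qquad(d\leq q\leq n).
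\]
Letting $s\to0$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Carl}]
We have $\int_\Sigma|x-z|^{-n}d\sigma(z)=c\dist(x,\Sigma)^{d-n}$, and $\int_{B(z,s)}k^2\leq\|\mu_f\|s^n$ for $z\in\Sigma$. Therefore
\begin{equation}\label{mean}
\fint_{\Sigma_0}Q_f(z,r)\,d\sigma\leq C\|\mu_f\|,\qquad \omega^2\leq C\|\mu_f\|\quad\text{on }\Sigma\times(0,\infty).
\end{equation}
Take $m=C\|\mu_f\|$ and $\tau$ large in \eqref{weak}. We obtain $G\subset E_m$ with $\sigma(G)\geq cr^d$ on which $f/L_0$ is bi-Lipschitz. Then $\Haus^d(f(G))\geq c(rL_0)^d$, and by quasisymmetry $f(G)$ is the required piece.

Now let $\|\mu_f\|\to0$, and let $\lambda$ be the ratio in Lemma \ref{omega}(c) for $B(z_0,20r)$. By Lemma \ref{metric}, $d_r(a,b)=(1+o(1))\lambda|a-b|$ on $\Sigma\cap B(z_0,r)$. Proposition \ref{twopoint} thus shows that
\begin{equation}\label{nearisom}
\lambda\,\Phi^{-1}\circ f^{-1}\ \text{ is $(1+o(1))$-bi-Lipschitz on }f(E_{m'}),\qquad m'=\|\mu_f\|^{1/2}.
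\end{equation}
Since $G\subset E_{m'}$, this completes (i).

For (ii), flatness follows from Lemma \ref{omega}(c) and \eqref{mean}. The function $z\mapsto\int_{B(z_0,2r)}k^2|x-z|^{-n}dx$ dominates $Q_f(z,r)$ on $\Sigma_0$, and its mean there is at most $C\|\mu_f\|$. Its BMO norm is also at most $C\|\mu_f\|$. Indeed, on a ball $\Sigma\cap B(z',s)$ the contribution of $x\in B(z',2s)$ has mean at most $C\|\mu_f\|$, and the remainder oscillates by at most
\[
Cs\int_{|x-z'|>2s}k^2|x-z'|^{-n-1}dx\leq C\|\mu_f\| .
\]
By the John--Nirenberg inequality, $\fint_{\Sigma_0}e^{2\Lambda Q_f(z,r)}d\sigma\leq C$ when $\|\mu_f\|$ is small. By \eqref{mean}, $\sigma(\Sigma_0\setminus E_{m'})=o(r^d)$. So \eqref{area} and Cauchy--Schwarz give $\Haus^d(f(\Sigma_0\setminus E_{m'}))=o((\lambda r)^d)$. Since $|\Phi(a)-a|=o(r)$, \eqref{nearisom} gives $\Haus^d(f(E_{m'}))\leq(1+o(1))v_d(\lambda r/2)^d$.

The set $f(B(z_0,r/2))$ contains the ball of radius $(1-o(1))\lambda r/2$ about $f(z_0)$, so the upper density bound follows. Together with (i), it shows that $f(\Sigma)$ is Ahlfors regular and has big pieces of bi-Lipschitz images. Thus it is uniformly rectifiable.
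\end{proof}

\begin{proof}[Proof of Theorem \ref{packing}]
Apply Lemma \ref{metric} with an $\epsilon$ to be chosen, and put $X=\frac1{2d}\log\det_g g_t$. Then $e^X\approx L$ and $t|\nabla X|\leq C_\epsilon\omega$. The trace of \eqref{m2} with respect to $g_t$ gives
\[
\partial_tX=\tfrac1d\dv Y_t+Y_t\cdot\nabla X+O_\epsilon(\omega^2/t)=\tfrac1d\dv Y_t+O_\epsilon(\omega^2/t).
\]
Set $V=(p/d)Y_t$ and
\[
W=\exp\big(pX-\Lambda_0U+(t-|z-z_0|)/r\big).
\]
Using $\partial_tU=-\omega^2/t$ and $t|\nabla U|\leq C_0\omega^2$, we find
\[
\frac{\partial_tW-\dv(WV)}W\geq\frac{\omega^2}t\big(\Lambda_0-C_{\epsilon,p}-C_0\Lambda_0|V|\big)+\frac{1-|V|}r .
\]
Choose $\epsilon$ so that $|V|\leq\min(\frac12,\frac1{2C_0})$, and then put $\Lambda_0=2C_{\epsilon,p}$. The right side is now nonnegative.

We may assume that the family of balls is finite. The function
\[
h(z)=\max\Big\{\tfrac12\min_ir_i,\ \max_i(r_i-|z-z_i|)\Big\}
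\]
is $1$-Lipschitz, and $0<\inf h\leq h\leq r$. Integrate over $\{(z,t):z\in\Sigma,\ h(z)<t<r\}$. By \eqref{qs}, $L(z,r)/L_0$ and its reciprocal are at most $C(1+|z-z_0|/r)^C$. So $W$ decays exponentially in $z$, and the divergence theorem gives
\[
\frac12\int_\Sigma W(z,h(z))\,d\sigma\leq\int_\Sigma\big[W(1+V\cdot\nabla h)\big]_{t=h(z)}d\sigma\leq\int_\Sigma W(z,r)\,d\sigma\leq Cr^dL_0^p .
\]
On $\Sigma\cap B(z_i,r_i/2)$ we have $r_i/2\leq h\leq r_i$. There $L(z,h(z))\approx L(z_i,r_i)$, and $U(z,h(z))\leq CQ(z_i,r_i,r)+C$ by Lemma \ref{omega}. Summing over these disjoint sets proves the theorem.
\end{proof}

\section{Corrugations and Counterexamples}

It remains to prove Theorems \ref{Dini}(ii) and \ref{Counter}. Both come from one construction, in the spirit of \cite{DT1}, which stretches a hypersurface conformally near a prescribed set. As before, we state it, apply it, and then prove it. In this section $d=n-1$, and $S$ is $S^{n-1}$ or $\RR^{n-1}$. We write points near $S$ as $z+y\nn$, where $z\in S$ and $\nn$ is the unit normal at $z$.

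\begin{proposition}\label{build}
There are $\Theta\geq32$, $\delta_*>0$ and $C$, depending only on $n$, with the following property. Define $a$ by $\Theta^a=\sqrt2$. Let $0<\beta_j\leq\delta_*$ and $\beta_j/2\leq\beta_{j+1}\leq\beta_j$ for $j\geq0$. Suppose either that $S=E=S^{n-1}$ and $0<r_0\leq\beta_0/C$, or that $S=\RR^{n-1}$, $E\subset S$ is compact and nonempty, and $r_0=1$. Put
\[
r_j=r_0\Theta^{-j},\qquad \delta_j(z)=\beta_j\Big(1+\frac{\dist(z,E)}{r_j}\Big)^{-a},\qquad \lambda_j=\prod_{i<j}(1+\delta_i^2)^{1/2}.
\]
Then $r_j|\nabla\log\lambda_j|\leq\delta_j^2$, and there are smooth $2$-quasiconformal diffeomorphisms $f^J$ of $\RR^n$ converging uniformly to a quasiconformal map $f$, such that:
\begin{enumerate}
\item[(a)] $f^J=\id$ at distance at least $r_0$ from $S$, and $f=f^J$ at distance at least $r_J$ from $S$. Also $f^J-\id$ and $Df^J-I$ tend to $0$ at infinity.
\item[(b)] Let $0\leq t\leq r_0$, and let $j\leq J$ be the largest index with $r_j\geq t$. Then $Df^J(z\pm t\nn)$ is within $C\lambda_j\delta_j$ of $\lambda_jSO(n)$, and
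\[
|f^J(z+t\nn)-f^J(z-t\nn)|=2t\lambda_j(1+O(\delta_j)),
\]
where $\lambda_j$ and $\delta_j$ are evaluated at $z$.
\end{enumerate}
\end{proposition}

In particular, for $r_{j+1}<t\leq r_j$ the limit map satisfies
\begin{equation}\label{limit}
\tK_f(z\pm t\nn)\leq C_1\delta_j(z),\qquad L(z,t)\approx\lambda_j(z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Dini}(ii)]
Take $S=E=S^{n-1}$ and a small $r_0$. Put $b_j=\min\{\delta_*,M(r_{j+1})/C_1\}$. This sequence is nonincreasing, $\sum b_j^2=\infty$, and $b_j\geq cr_0^a2^{-j/2}$. Let
\[
\beta_j=\inf_{i\geq j}2^{i-j}b_i .
\]
Then $\beta_j/2\leq\beta_{j+1}\leq\beta_j\leq b_j$, and $\beta_0\geq cr_0^a\geq Cr_0$ if $r_0$ is small. For large $j$, the terms with $i\geq3j$ exceed $\delta_*$, so $\beta_j\geq b_{3j}$. Hence $\sum\beta_j^2=\infty$.

By \eqref{limit}, $\tK_f(A_t)\leq M(t)$, and $|f(z)-f(z')|/|z-z'|\to\infty$ uniformly on $S$ as $|z-z'|\to0$. So every subset of $f(S)$ with finite $\Haus^d$ measure has a null preimage, and $f(S)$ is not $\sigma$-finite.
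\end{proof}

\begin{remark}\label{rigid}
Let $n\geq3$. By compactness and Liouville's theorem, for each $j$ and $t\in(0,1)$ there is $\eta(j,t)>0$ with the following property. If $f$ is $j$-quasiconformal and $\tK_f(A_t)\leq\eta(j,t)$, then $f(S^{n-1})$ is within Hausdorff distance $j^{-1}\diam f(S^{n-1})$ of a round sphere. Choose inductively decreasing sequences with $0<\eta_j\leq\eta(j,t_j)$ and $\eta_j^2\log(t_j/t_{j+1})\geq1$, and put $M=\eta_j$ on $(t_{j+1},t_j]$. Then $\int_0M^2dt/t=\infty$, yet $\tK_f(A_t)\leq M(t)$ forces $f(S^{n-1})$ to be round.
\end{remark}

The next lemma is a version, in all dimensions, of Bishop's construction of curves in carpets \cite{B}.

\begin{lemma}\label{curve}
Let $d\geq2$, $\frac1{d+1}<\gamma<1$ and $c_1,c_2>0$. Put $\ell_q=c_12^{-q^2}$ and $s_q=q^{-\gamma}\ell_q$, and let $Z_q\subset\RR^d$ be $\ell_q$-separated sets. If $q_0$ is large, then every ball of radius $c_2\ell_{q_0-1}$ contains a nonconstant rectifiable curve at distance at least $s_q$ from $Z_q$ for all $q\geq q_0$.
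\end{lemma}

\begin{proof}
Start with a concentric circle of half the radius, and modify it successively for $q=q_0,q_0+1,\dots$. At step $q$, write $s,\ell,Z$ for $s_q,\ell_q,Z_q$. We are given a smooth closed curve $\Gamma$, parameterized by arclength, with length $|\Gamma|>\ell$ and curvature at most $s/\ell^2$. By averaging, we can translate $\Gamma$ by at most $\ell$ so that it spends time at most $C(s/\ell)^d|\Gamma|$ within distance $3s$ of $Z$.

Let $\tau_i$ be the parameters at which $|\Gamma(\tau)-p|$ has a local minimum less than $2s$, for some $p\in Z$. The function $|\Gamma-p|^2$ has second derivative at least $1$ while $\Gamma\in B(p,\ell)$. Since $Z$ is $\ell$-separated, the $\tau_i$ are therefore $\ell/2$-separated. Also, every parameter with $\dist(\Gamma(\tau),Z)<2s$ is within $5s$ of some $\tau_i$. Each $\tau_i$ accounts for time at least $2s$ within distance $3s$ of $Z$, so there are at most $Cs^{d-1}\ell^{-d}|\Gamma|$ of them.

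Fix a bump function $\psi$ supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. Choose unit vectors $e_i\perp\Gamma'(\tau_i)$, and add $\sum_i10s\,\psi((\tau-\tau_i)/\ell)e_i$ to $\Gamma$. On $|\tau-\tau_i|\leq\ell/4$, the old curve is within $s$ of its tangent line at $\tau_i$. It follows that the new curve stays at distance at least $2s$ from $Z$. On the same interval $|\langle\Gamma',e_i\rangle|\leq s/\ell$, so each bump adds length at most $Cs^2/\ell$. Thus the length is multiplied by at most $1+C(s/\ell)^{d+1}$. The new curvature is at most $Cs/\ell^2\leq s_{q+1}/\ell_{q+1}^2$, so we can continue.

Since $\gamma(d+1)>1$, the lengths stay bounded. Step $q$ moves points by at most $2\ell_q$, and $\sum_{q'>q}2\ell_{q'}\leq s_q$. The total displacement is much smaller than the initial radius. So the limit curve has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Counter}]
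For $q\geq1$ put $\rho_q=2^{-q^2}$, and let $m_q$ be the power of two with $2q^{1/d}\leq m_q<4q^{1/d}$. In every cube of the grid $\rho_q\mathbb Z^d$, call the concentric open cube of side $\rho_q/m_q$ a \emph{hole} of generation $q$, and the concentric open cube of side $\rho_q/(2m_q)$ its \emph{core}. Up to a null set, each core is a union of cubes of the next grid. Let $E$ be $[-1,1]^d$ with all holes removed. For small $\epsilon>0$, apply Proposition \ref{build} with $S=\RR^d$ and
\[
\beta_j^2=\frac{\epsilon^2}{(j+2)\log(j+2)} .
\]

\emph{Step 1: an exponential estimate.} Let $B\subset S$ be a ball of radius $t$, and let $m$ be the largest index with $r_m\geq t$, or $m=0$ if $t>1$. We claim that
\begin{equation}\label{expo}
\fint_B\exp\Big(d\sum_{j\geq m}\delta_j^2\Big)d\sigma\leq1+C\epsilon^2 .
\end{equation}
The ball $B$ is covered by grid cubes of a generation $l\leq C\sqrt{m+1}$, of total measure at most $C\sigma(B)$. In each of them, the points outside the cores of generations $l,\dots,l'$ fill the proportion
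\[
\prod_{q=l}^{l'}\big(1-(2m_q)^{-d}\big)\leq C(l/l')^c .
\]
A point within $r_i$ of $E$ avoids all cores of generations $q\leq\sqrt i-1$. Hence
\[
\sigma\{z\in B:\dist(z,E)\leq r_i\}\leq C\Big(\frac{m+1}{i+1}\Big)^c\sigma(B)\qquad(i\geq m).
\]
Let $i(z)$ be the largest $i\geq m$ with $\dist(z,E)\leq r_i$, or $m$ if there is none. We have shown that $T=\log\frac{i(z)+1}{m+1}$ has an exponential tail on $B$. For $j>i(z)$ we have $\delta_j^2\leq C\epsilon^22^{i(z)-j}$, so $\sum_{j\geq m}\delta_j^2\leq C\epsilon^2(1+T)$. This proves \eqref{expo}. By \eqref{limit} and \eqref{expo}, $\|\mu_f\|\leq C\epsilon^2$.

\emph{Step 2: there is no bi-Lipschitz chart.} Suppose that $h$ is a bi-Lipschitz embedding of a neighborhood of $f(0)$ in $f(S)$ into $\RR^d$. Then $G=h\circ f$ is defined on a ball $O\subset\RR^d$ about $0$. Since $1\leq\lambda_j\leq C\log(j+2)$, \eqref{limit} shows that $|G(x)-G(y)|\geq c_1|x-y|$. It also shows that the image of a hole of generation $q$ has diameter at most $C\rho_qq^{-1/d}\log(q+1)$.

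Fix $\gamma\in(\frac1{d+1},\frac1d)$, and let $Z_q$ consist of the images of the centers of the holes of generation $q$ contained in $O$. For large $q$, the images of these holes lie within distance less than $s_q$ of $Z_q$. The ball $B(0,\rho_{q_0-1}/4)$ misses all holes of generations less than $q_0$. By invariance of domain, its image contains a ball of radius $c\ell_{q_0-1}$. So Lemma \ref{curve} gives a nonconstant rectifiable curve $\Gamma\subset G(E\cap O)$.

On $E$, however, $\delta_j=\beta_j$, so $\lambda_j\to\infty$ uniformly. Thus $|x-y|=o(|G(x)-G(y)|)$ uniformly on $E\cap O$ as $|x-y|\to0$. The curve $G^{-1}\circ\Gamma$ then has length zero, which is absurd. This proves (i).

\emph{Step 3: smooth examples.} Let $\hat f^J=\id+\zeta(x/R_J)(f^J-\id)$, where $\zeta$ is a compactly supported cutoff equal to $1$ on $B_1$. By (a), we can choose $R_J\geq J$ so large that $\hat f^J-f^J$ is $\epsilon$-Lipschitz. Since $\lambda_j\geq1$, the estimates in (b) hold for $\hat f^J$ with $\epsilon$ in place of $\delta_j$. So $\hat f^J$ is a local diffeomorphism equal to the identity near infinity, and hence a $(1+C\epsilon)$-quasiconformal diffeomorphism. Put $S_J=\hat f^J(S)$. Below, $o(1)\to0$ as $\epsilon\to0$, uniformly in $J$, $z$ and $t$.

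By compactness, on $B(z,2t)$ the map $\hat f^J$ is within $o(1)\lambda t$ of a similarity of ratio $\lambda$. So $S_J$ is $o(1)$-Reifenberg flat. Let $m\leq J$ be the largest index with $r_m\geq t$, or $m=0$ if $t>1$. By (a) and (b), $\lambda=(1+o(1))\lambda_m(z)$, and $\lambda_m$ is constant up to a factor $1+o(1)$ on $S\cap B(z,t)$. The area element of $\hat f^J|_S$ is $(1+o(1))\lambda_J^d$. Using \eqref{expo} when $m<J$, we get
\[
\Haus^d\big(\hat f^J(S\cap B(z,t))\big)\leq(1+o(1))v_d(\lambda t)^d .
\]
Hence $\Haus^d(S_J\cap B)\leq(1+o(1))v_dR^d$ for every ball $B=B(w,R)$ centered on $S_J$.

Let $\nu$ be the unit normal of $S_J$, and let $\nu_B$ be the correspondingly oriented normal of the approximating plane. One side of $S_J$ meets $\partial B$ in a hemisphere, up to a band of width $o(R)$. The divergence theorem gives $\int_{S_J\cap B}\nu\cdot\nu_B=(1+o(1))v_dR^d$. Therefore
\[
\fint_{S_J\cap B}|\nu-\nu_B|^2=2-2\fint_{S_J\cap B}\nu\cdot\nu_B=o(1).
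\]
For small $\epsilon$, then, every $S_J$ has the flatness and the BMO bound required in (ii). Finally, $\hat f^J\to f$ locally uniformly. If all the $S_J$ were $L_*$-bi-Lipschitz equivalent to $\RR^d$, the Arzel\`a--Ascoli theorem would give a bi-Lipschitz embedding of $f(S)$ into $\RR^d$. This contradicts Step 2.
\end{proof}

We turn to the proof of Proposition \ref{build}. Its inductive step is a small-amplitude form of the corrugations of Nash and Kuiper \cite{N,Ku}, organized in stages as in \cite{CDS}. Again $g$ denotes the metric of $S$.

\begin{lemma}\label{stage}
There are $\eta,\delta_*>0$ and $\Theta\geq32$, depending only on $n$, with the following property. Let $0<r\leq1$, and let $\delta\leq\delta_*$ and $\lambda$ be positive locally Lipschitz functions on $S$ with $r|\nabla\delta|\leq\delta$ and $r|\nabla\lambda|\leq\delta^2\lambda$. Suppose that $u:S\to\RR^n$ is smooth and
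\begin{equation}\label{adm}
|u^*e-\lambda^2g|\leq\eta\lambda^2\delta^2,\qquad r|\nabla(u^*e)|\leq\lambda^2\delta^2,\qquad r|\nabla^2u|\leq\lambda\delta .
\end{equation}
Then there is a smooth $v$ with $|v-u|+r|\nabla v-\nabla u|\leq Cr\lambda\delta$ that satisfies \eqref{adm} with $(r/\Theta,\ \lambda\sqrt{1+\delta^2},\ \delta/4)$ in place of $(r,\lambda,\delta)$.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_m$ be the vectors $e_i$ and $e_i\pm e_j$ of $\RR^n$. The matrices $\xi_i\otimes\xi_i$ span the symmetric matrices, and $I$ is a positive combination of them. So for some $\eta>0$, each symmetric $H$ with $|H-I|\leq2\eta$ can be written as $\sum c_i(H)^2\xi_i\otimes\xi_i$ with smooth $c_i>0$.

Take $H=I+\delta^{-2}(g-\lambda^{-2}u^*e)$, where the tensor in parentheses is extended by zero in the normal direction. Put $a_i=\lambda\delta c_i(H)$. By \eqref{adm}, $|a_i|+r|\nabla a_i|\leq C\lambda\delta$. If $\xi^\top$ denotes the part of $\xi$ tangent to $S$, then
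\begin{equation}\label{decomp}
u^*e+\sum_ia_i^2\,\xi_i^\top\otimes\xi_i^\top=\lambda^2(1+\delta^2)g .
\end{equation}

We add these $m$ terms one at a time. Let $N$ be large; the constants below do not depend on $N$. Suppose that $w$ satisfies \eqref{adm} at a scale $\rho\leq r$, with an extra factor $C$ on each right side. Let $\nu$ be its unit normal, so that $\rho|\nabla\nu|\leq C\delta$. Put
\[
\rho'=\rho/N,\qquad \vartheta=\xi_i\cdot z/\rho',\qquad b=\sqrt2\,a_i,\qquad T=-\frac{a_i^2}{4\lambda^2}\nabla w(\xi_i^\top).
\]
Then $|T|+\rho|\nabla T|\leq C\lambda\delta^2$. Let a tilde denote mollification on $S$ at scale $\rho'$. For any Lipschitz $\varphi$, the quantities $|\tilde\varphi-\varphi|/\rho'$, $|\nabla\tilde\varphi|$ and $\rho'|\nabla^2\tilde\varphi|$ are at most $C\sup|\nabla\varphi|$, with the supremum taken over a ball of radius $\rho'$. On such a ball $\lambda$ and $\delta$ vary by bounded factors. Define
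\[
w'=w+\rho'\big(\tilde b\,\tilde\nu\sin\vartheta+\tilde T\sin2\vartheta\big).
\]
Differentiation gives
\begin{align*}
\nabla w'&=\nabla w+(b\nu\cos\vartheta+2T\cos2\vartheta)\otimes\xi_i^\top+\nu\otimes O(\lambda\delta/N)+O(\lambda\delta^2/N),\\
\nabla^2w'&=\nabla^2w+\nu\otimes O(\lambda\delta/\rho')+O(\lambda\delta^2/\rho').
\end{align*}
We have $\nu\perp\nabla w$, $w^*e=\lambda^2(g+O(\delta^2))$ and $2\cos^2\vartheta-\cos2\vartheta=1$. Hence the first formula yields
\[
w'^*e=w^*e+a_i^2\,\xi_i^\top\otimes\xi_i^\top+O\big(\lambda^2\delta^2(N^{-1}+\delta^2)\big).
\]
The two formulas together give $\rho'|\nabla^2w'|\leq C\lambda\delta$ and $\rho'|\nabla(w'^*e)|\leq C\lambda^2\delta^2$. So $w'$ satisfies our hypothesis at scale $\rho'$.

Start from $w=u$ and $\rho=r$, and let $v$ be the result of the $m$ steps. By \eqref{decomp},
\[
|v^*e-\lambda^2(1+\delta^2)g|\leq C\lambda^2\delta^2(N^{-1}+\delta_*^2).
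\]
Choose $N$ and $\delta_*$ to make this at most $\eta\lambda^2\delta^2/16$, and take $\Theta=CN^m$ with $C$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{build}]
We have $r_j|\nabla\delta_j|\leq\delta_j$ and $\delta_j/4\leq\delta_{j+1}\leq\delta_j$. By induction,
\[
r_{j+1}|\nabla\log\lambda_{j+1}|\leq2\delta_j^2/\Theta\leq\delta_{j+1}^2 .
\]
The inclusion $u_0:S\to\RR^n$ satisfies \eqref{adm} for $(r_0,1,\delta_0)$. So Lemma \ref{stage} produces smooth maps $u_j$ that satisfy \eqref{adm} for $(r_j,\lambda_j,\delta_j)$.

Let $\nu_j$ be the positively oriented unit normal of $u_j$, and set
\[
f_j(z+y\nn)=u_j(z)+y\,d^{-1/2}|\nabla u_j(z)|\,\nu_j(z).
\]
Thus $f_0=\id$. For $|y|\leq r_j$, the matrix $Df_j$ is within $C\lambda_j\delta_j$ of $\lambda_jSO(n)$; on the sphere we use $r_j\leq\delta_j$ here. In the same region,
\[
|f_{j+1}-f_j|+r_j|Df_{j+1}-Df_j|\leq Cr_j\lambda_j\delta_j .
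\]
Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1/\Theta]$ and to $0$ on $[1,\infty)$. Define
\[
f^J=\id+\sum_{j<J}\chi(|y|/r_j)(f_{j+1}-f_j).
\]
For $r_{j+1}\leq|y|\leq r_j$ with $j<J$, this equals $f_j+\chi(|y|/r_j)(f_{j+1}-f_j)$. For $|y|\leq r_J$ it equals $f_J$. The estimates in (b) follow, since the terms $u_j$ cancel in $f^J(z+t\nn)-f^J(z-t\nn)$.

After decreasing $\delta_*$, each $f^J$ is a local diffeomorphism with dilatation at most $2$. It is at bounded distance from the identity, so it is proper and hence a diffeomorphism of $\RR^n$. Since $\sum_jr_j\sup\lambda_j<\infty$, the maps $f^J$ converge uniformly. The limit is nonconstant, and therefore $2$-quasiconformal. Finally, (a) follows from the formula for $f^J$, because in the hyperplane case each $\delta_j$ tends to $0$ at infinity.
\end{proof}

\end{document}
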